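\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{mathptmx}

\newcommand{\opt}{{\text{\sc opt}}}
\newcommand{\ex}{{\mathbb{E}}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bL}{{\bf L}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Tight Bounds for Online Load Balancing\\ on Unrelated Machines with Startup Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the online {\em machine activation} problem, $n$ jobs arrive one at a time and are
assigned to $m$ unrelated machines, each of which charges a startup cost if it is used.
Azar and Panigrahi gave an $(O(\log (mn)\log m), O(\log m))$-competitive algorithm for
the cost and the makespan. For the $q$-norm of the loads, Azar, Cohen, and Panigrahi
obtained the same cost ratio with a load ratio of $O(q^2\log^{1/q}(mn))$. We give a
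polynomial-time randomized algorithm with competitive ratio
$(O(\log m\log(2+n/\log m)),\, O(\min\{q,\log m,\log n\}))$ for every $1\le q\le\infty$.
Its load guarantee holds with probability one.

We also prove, without complexity assumptions, that both factors are optimal whenever
$\log^{3+\gamma} n\le m\le 2^n$ for a fixed $\gamma>0$. The lower bound on the cost holds
for unweighted online set cover. It therefore determines the randomized competitive ratio
of that problem in this range, removing the $\log\log$ factors from a recent bound of Levin.
For smaller $m$, we determine the cost ratio up to a factor of $O(\log\log n)$.
\end{abstract}

\section{Introduction}

A data center can save energy by leaving machines switched off, but this increases the
load on the machines that remain. Khuller, Li, and Saha~\cite{KLS} modeled this tension
by the {\em machine activation} problem, which contains both set cover and load balancing
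on unrelated machines. Azar and Panigrahi~\cite{AP} initiated the study of its online version.

Formally, there is a set $M$ of $m\ge 2$ machines with {\em startup costs} $c_i\ge 0$, and
$n\ge 2$ jobs arrive online. Job $j$ reveals its {\em processing times}
$p_{ij}\in[0,\infty]$ and must be assigned to a machine at once. The {\em cost} of a
schedule is the total startup cost of the machines it uses. The {\em load} $\ell_i$ is the
total processing time assigned to machine $i$. We measure the loads by $\|\ell\|_q$ for a
given $q\in[1,\infty]$, so that $q=\infty$ is the makespan.

As in~\cite{ACP}, the algorithm is given $\bC,\bL>0$ and is promised that some schedule
$\opt$ has cost at most $\bC$ and norm at most $\bL$. (Knowing $\bL$ alone is not
enough; see~\cite{BF}.) The algorithm is {\em $(\alpha,\beta)$-competitive} if, on every
input fixed in advance, its expected cost is at most $\alpha\bC$ and its expected norm is
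at most $\beta\bL$. We write $\log$ for the binary logarithm.

The best known ratios were $(O(\log(mn)\log m),O(\log m))$ for the
makespan~\cite{AP,ABFP}, $(O(\log m\log n),O(1))$ for $q=1$, and
$(O(\log(mn)\log m),O(q^2\log^{1/q}(mn)))$ for general $q$~\cite{ACP}.

\paragraph{Our Contributions.}
Define
\[
\rho(m,n)=\min\Big\{n,\ \log m\cdot\log\Big(2+\frac{n}{\log m}\Big)\Big\}.
\]
This is always $O(\log m\log n)$, and it is $\Theta(\log m\log n)$ when
$m\le 2^{n^{1-\Omega(1)}}$.

\begin{theorem}\label{thm:main}
For every $q\in[1,\infty]$, there is a polynomial-time randomized online algorithm for
machine activation with competitive ratio
$(O(\rho(m,n)),\,O(\min\{q,\log m,\log n\}))$. Its load bound holds with probability one.
Moreover, for finite $q$ and any $\epsilon\in(0,1]$, the load ratio can be made
$(1+\epsilon)/(2^{1/q}-1)$ with cost ratio $O(\rho(m,n)/\epsilon)$.
\end{theorem}

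The factor $1/(2^{1/q}-1)\le q/\ln 2$ is the ratio of the greedy algorithm when there are
no startup costs~\cite{Car}. For $1<q\le\log m$, the theorem improves the load ratio
of~\cite{ACP} to $O(q)$. For the makespan, it improves both factors of~\cite{AP} when
$n=m^{o(1)}$. For larger $n$, it matches them and makes the load bound certain.

Our second result shows that neither factor can be improved, however much is given up in
the other.

\begin{theorem}\label{thm:lower}
Fix $\gamma>0$. Every $(\alpha,\beta)$-competitive randomized online algorithm,
regardless of its running time, has $\beta=\Omega(\min\{q,\log m,\log n\})$. If
$m\ge\log^{3+\gamma}n$, it also has $\alpha=\Omega_\gamma(\rho(m,n))$, even on instances of
unweighted online set cover.
\end{theorem}

The bound on $\beta$ follows from the construction of Azar, Naor, and Rom~\cite{ANR}.
The bound on $\alpha$ is new. Korman~\cite{Kor} proved $\Omega(\log m\log n)$ for
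polynomial-time algorithms, assuming ${\sf NP}\not\subseteq{\sf BPP}$. The best
unconditional bound was that of Levin~\cite{Lev}, namely
$\Omega(\log m\log n/(\log\log m+\log\log n))$ for $\log^2 n\le m\le 2^n$.
Theorems~\ref{thm:main} and~\ref{thm:lower} show that the randomized competitive ratio
of online set cover, with $m$ sets and $n$ arriving elements, is $\Theta(\rho(m,n))$ for
all $m\ge\log^{3+\gamma}n$.

When there are very few machines, $\rho(m,n)$ is no longer the right answer.

\begin{theorem}\label{thm:few}
For every $q\in[1,\infty]$, there is an exponential-time randomized online algorithm with
competitive ratio $(O(\sqrt{m\log m}),\,O(\min\{q,\log m,\log n\}))$.
\end{theorem}

We do not obtain tight cost ratios for $m<\log^{3+\gamma}n$. Using the lower bounds
of~\cite{Lev}, the optimal ratio lies between $\Omega(\log n)$ and $O(\log n\log\log n)$
for $\log^2 n\le m<\log^{3+\gamma}n$, and between $\Omega(\sqrt m)$ and
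$O(\sqrt{m\log m})$ for $m<\log^2 n$.

\paragraph{Our Techniques.}
Like~\cite{AP}, we rank machines by a marginal cost, activate them fractionally by the
multiplicative updates of Alon {\em et al.}~\cite{AAABN}, and round with random thresholds.
The difference is that we never split a job. Instead, we {\em offer} it to a set of
machines and add its entire processing time to a {\em virtual load} on each of them.
Whichever of these machines receives the job, the true loads stay below the virtual ones,
so no concentration bound is needed. The virtual loads may be very large in total.
However, the analysis of the greedy algorithm~\cite{AAGKKV,Car} needs to control them only
on the machines of $\opt$. We achieve this by making every offer to a partially active
machine move that machine toward full activation.

The lower bound starts from Levin's game~\cite{Lev}, in which a secret path in a randomly
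colored tree is revealed bit by bit and the jobs are the boundaries of small subtrees. That
game forces a ratio of $\Omega(\log n)$. Each repetition of it multiplies the number of
machines by $\log^{\Theta(1)}n$, which causes the $\log\log n$ loss. We design a game that has
many optimal solutions, one for each slowly changing sequence of labels. This freedom lets
us hide the next game in the {\em same} labels, so that a repetition multiplies the number
of machines only by a constant. Besides Levin's coloring argument, we use the amplification
of~\cite{Kor,Lev}, partition systems in the style of Lund and Yannakakis~\cite{LY}, and
Bene\v{s} networks~\cite{Ben}.

\paragraph{Previous Work.}
Offline, machine activation admits an $(O(\log n),O(1))$-approximation for the
makespan~\cite{KLS}. Online and without startup costs, the optimal ratios are
$\Theta(\log m)$ for the makespan~\cite{AAFPW,ANR} and $\Theta(q)$ for $q$-norms with
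$q\le\log m$~\cite{AAGKKV,Car}. Bhaskar and Fleischer~\cite{BF} studied the sum of the cost
and the makespan. Kesselheim, Molinaro, Patton, and Singla~\cite{KMPS} gave polylogarithmic
ratios for a broad class of single-objective scheduling problems. For online set cover,
Korman~\cite{Kor} gave an $\widetilde O(\sqrt m)$-competitive algorithm, which
Theorem~\ref{thm:few} extends. Doron-Arad and Naor~\cite{DN} proved an $\Omega(\sqrt m)$
lower bound for that problem using exponentially many elements.

\section{The Fractional Algorithm}\label{sec:fractional}

This section describes a deterministic procedure that maintains a fractional activation
$x_i\in(0,1]$ and a virtual load $v_i$ for each machine, and chooses a set $O_j$ of machines
to which job $j$ is offered. Machine $i$ is {\em fully active} if $x_i=1$.

It suffices to achieve load ratio $O(q)$ for finite $q$. Indeed, suppose that
$q>q'=\log\min\{m,n\}$. Since $\opt$ uses at most $2^{q'}$ machines, its $q'$-norm is at most
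$2\bL$. We then run the algorithm for $q'$ and use $\|\ell\|_q\le\|\ell\|_{q'}$. This
reduction is the only place where $n$ must be known.

Let $M_\opt$ be the set of machines used by $\opt$, let $\opt(j)$ be its machine for job
$j$, and let $\ell^*$ be its load vector. Set
\[
U=\frac{(1+\epsilon)\bL}{2^{1/q}-1},\qquad
\delta=\frac{\epsilon\,U^q}{2(1+\epsilon)},\qquad
K_j=2\ln\Big(2+\frac{j}{\ln m}\Big).
\]

\subsection{The Algorithm}

\paragraph{Pre-processing.}
Discard all machines with $c_i>\bC$. Each remaining machine has a {\em quota}
$\tau_i=\delta c_i/\bC$ and a {\em credit} $b_i\in[0,\tau_i]$. Initially $b_i=v_i=0$. The credit
determines the activation: $x_i=m^{b_i/\tau_i-1}$, with $x_i=1$ if $\tau_i=0$.

\paragraph{Online Algorithm.}
When job $j$ arrives, let $d_{ij}=(v_i+p_{ij})^q-v_i^q$, and let $\bar b_i$ be the current
credits. Raise a {\em price} $\theta$ continuously from $0$. Machine $i$ joins an initially
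empty set $S$ when $\theta$ reaches $d_{ij}$; tied machines join one at a time. Every member
of $S$ has credit $b_i=\min\{\bar b_i+\theta,\tau_i\}$. Stop as soon as one of the following
holds, checking also after each machine joins.
\begin{itemize}
\item {\bf Type A:} some $i\in S$ is fully active. Set $O_j=\{i\}$.
\item {\bf Type B:} no member of $S$ is fully active, and $\sum_{i\in S}x_i\ge K_j$. Set
$O_j=S$.
\end{itemize}
Let $\theta_j$ be the final price. For every $i\in O_j$, add $p_{ij}$ to $v_i$.

The process stops because $\opt(j)$ eventually joins $S$ and becomes fully active. At the
stop, $\sum_{i\in S}x_i\le K_j+1$, since this sum jumps by at most 1 at a time. The analysis
allows a type B stop at any point where the sum lies in $[K_j,K_j+1]$, so the price can be
found by sorting and binary search.

\subsection{Analysis}

Let $\Theta=\sum_j\theta_j$. Our goal is the following lemma.

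\begin{lemma}\label{lma:fractional}
At the end of the algorithm, $\Theta+\delta\le U^q$ and
$\sum_i c_ix_i\le\bC+(K_n+1)(1+2/\epsilon)\,\bC\ln m$.
\end{lemma}

We first bound the virtual loads on $M_\opt$ by the prices, and then bound the prices by
these virtual loads. Both steps use $\sum_{i\in M_\opt}\tau_i\le\delta$. Below, $v_i$ denotes
the final virtual load, and $V=(\Theta+\delta)^{1/q}$.

\begin{lemma}\label{lma:virtual}
$\sum_{i\in M_\opt}v_i^q\le V^q$.
\end{lemma}
\begin{proof}
A job of type A raises the $q$-th power of a single virtual load, by $d_{ij}\le\theta_j$.
These jobs contribute at most $\Theta$. A job of type B raises that of each $i\in O_j$ by
$d_{ij}\le\theta_j$. Since $i$ is not fully active, its credit rises by exactly $\theta_j$.
So these jobs contribute at most $\tau_i$ on machine $i$, and at most $\delta$ on $M_\opt$.
\end{proof}

\begin{lemma}\label{lma:price}
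$\Theta\le\delta+(V+\bL)^q-V^q$.
\end{lemma}
\begin{proof}
Let $i=\opt(j)$, and suppose that $\theta_j>d_{ij}$. Then $i$ was a member of $S$, and was
not fully active, at every price in $[d_{ij},\theta_j)$. Its credit therefore rose by exactly
$\theta_j$. Jobs of this kind have total price at most $\delta$, so
$\Theta\le\delta+\sum_j d_{\opt(j)j}$.

The increments of the convex function $t^q$ grow with the base point. Hence the jobs with
$\opt(j)=i$ satisfy $\sum_j d_{ij}\le(v_i+\ell_i^*)^q-v_i^q$. Let
$W=(\sum_{i\in M_\opt}v_i^q)^{1/q}$. Minkowski's inequality gives
\begin{equation}\label{eqn:greedy}
\sum_j d_{\opt(j)j}\le(W+\bL)^q-W^q.
\end{equation}
The right side is non-decreasing in $W$, and $W\le V$ by Lemma~\ref{lma:virtual}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:fractional}]
Lemma~\ref{lma:price} says that $2V^q-(V+\bL)^q\le2\delta$. Suppose that $V>U$. The convex
function $s\mapsto(1+s(2^{1/q}-1))^q$ equals 1 at $s=0$ and 2 at $s=1$. Evaluating it at
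$s=1/(1+\epsilon)$ gives $(1+\bL/V)^q\le1+1/(1+\epsilon)$. Then
$2V^q-(V+\bL)^q\ge\epsilon V^q/(1+\epsilon)>2\delta$, a contradiction. Thus $V\le U$, and
consequently $\Theta/\delta\le1+2/\epsilon$.

Initially, $\sum_i c_ix_i\le\bC$. Job $j$ raises the credit of each $i\in S$ by at most
$\theta_j$. Since $x_i$ is convex in $b_i$, a term $c_ix_i$ with $c_i>0$ rises by at most
$c_ix_i'\theta_j\ln m/\tau_i=x_i'\theta_j\bC\ln m/\delta$, where $x_i'$ is the new activation.
Now use $\sum_{i\in S}x_i'\le K_n+1$ and sum over the jobs.
\end{proof}

\section{The Online Randomized Rounding Procedure}\label{sec:rounding}

\subsection{The Algorithm}

Draw independent uniform thresholds $r_i\in[0,1]$ in advance, and call machine $i$
{\em available} if $r_i\le x_i$. When job $j$ arrives, run the fractional algorithm. Assign
the job to an available machine of $O_j$ if there is one, and to any machine of $O_j$
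otherwise. The fractional algorithm does not see these choices.

\subsection{Analysis}

\begin{lemma}\label{lma:load}
For every outcome of the thresholds, $\|\ell\|_q\le U$.
\end{lemma}
\begin{proof}
A machine receives only jobs that were offered to it, so $\ell_i\le v_i$ at all times. By
convexity, assigning $j$ to $i\in O_j$ raises $\ell_i^q$ by at most $d_{ij}\le\theta_j$. Hence
$\|\ell\|_q^q\le\Theta\le U^q$.
\end{proof}

\begin{lemma}\label{lma:cost}
The expected cost is $O(\rho(m,n)/\epsilon)\,\bC$.
\end{lemma}
\begin{proof}
The machines that become available have expected cost $\sum_i c_ix_i$, which is bounded by
Lemma~\ref{lma:fractional}. A job of type A always finds an available machine. A job of type
B fails to find one with probability $\prod_{i\in O_j}(1-x_i)\le e^{-K_j}$, and it then costs
at most $\bC$. These failures cost at most
$\bC\sum_{j\ge1}(2+j/\ln m)^{-2}\le\frac12\bC\ln m$ in expectation. Finally, at most $n$
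machines are used, so the cost never exceeds $n\bC$.
\end{proof}

Lemmas~\ref{lma:load} and~\ref{lma:cost} prove Theorem~\ref{thm:main}.

\section{The Lower Bounds}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. By Yao's principle, it suffices to analyze
deterministic algorithms on random instances. Unusable machines and jobs of size zero pad an
instance to exactly $m$ machines and $n$ jobs.

For the load, we recall the construction of~\cite{ANR}. Let
$g=\lfloor\min\{q,\log m,\log n\}\rfloor$, and start with a set of $2^g$ machines of cost zero.
Repeat the following $g$ times: release half as many unit jobs as there are machines in the
current set, each restricted to that set, and then discard a random half of the set. Placing
each batch on the machines discarded after it gives norm at most $2^{g/q}\le2$. In the online
schedule, the last remaining machine has expected load $g/2$. So $\beta\ge g/4$.

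In the rest of the section, all costs are 1 and all processing times are $0$ or $\infty$. We
identify a job with the set of machines on which it takes time $0$. A set of machines
{\em covers} a job if it intersects it. An algorithm with finite load must cover each job on
arrival, so this is unweighted online set cover. We allow the algorithm to activate machines
before it needs them.

\subsection{The Basic Game}

Fix an integer $h$ so large that $r=2h+11$ satisfies $13+\log(4r)\le\gamma h$. Hidden
constants may depend on $h$. For a large integer $\mu$, put
\[
Q=2^\mu,\qquad R=Q^h,\qquad T=R\mu,\qquad\text{so that}\quad RT\le Q^{r-10}.
\]
A {\em block} is a string of $\mu$ bits, and a {\em label} is a string of $r$ blocks. Let
$\Sigma$ be the set of all $Q^r$ labels. Two labels are {\em adjacent} if they differ in at most
one block. A {\em walk} is a sequence of labels in which consecutive labels are adjacent.

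The {\em secret} of the game is a uniformly random string $w=w_1\cdots w_{2R}$ of $2R$ blocks.
We write $w_{\le j}$ for its first $j$ blocks, and $z\oplus w_j$ for the label $z$ with $w_j$
added modulo 2 to its last block. Each string $u$ of at most $2R$ blocks has a public
permutation $\pi_u$ of $\Sigma$. The machines are the triples $(j,a,z)$ with {\em row}
$j\in[2R]$, {\em kind} $a\in\{1,2,3\}$, and label $z\in\Sigma$. For a walk
$\xi=(\xi_1,\ldots,\xi_{2R})$, define
\[
H(w,\xi)=\big\{(j,1,\xi_j),\ (j,2,\xi_j\oplus w_j),\ (j,3,\pi_{w_{\le j}}(\xi_j)):j\in[2R]\big\}.
\]

\begin{lemma}\label{lma:game}
For all large $\mu$, there are permutations $\pi_u$ and batches of jobs $B_0,\ldots,B_{T-1}$,
where $B_t$ depends only on the first $t$ bits of $w$, with the following properties.
\begin{enumerate}
\item[(a)] There are $2^{O(T)}$ jobs in total.
\item[(b)] For every walk $\xi$, the set $H(w,\xi)$ covers all the jobs.
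\item[(c)] Suppose that at each step $t$ an algorithm knows only the first $t$ bits of $w$ and
covers $B_t$. Then it activates at least $RT/(50r)$ machines in expectation.
\end{enumerate}
\end{lemma}

\paragraph{The permutations.}
A {\em node} in row $j\in\{0,\ldots,2R\}$ is a pair $(u,z)$, where $u$ has $j$ blocks and
$z\in\Sigma$. It is a {\em parent} of the node $(u',z')$ if $u'$ extends $u$ by one block and $z'$
is adjacent to $z$. A node has at most $\Delta=rQ^2$ children. For $j\ge1$, the machine of the
node is $\sigma(u,z)=(j,3,\pi_u(z))$.

A set of nodes $G$ {\em grows from} a set $S$ if every node of $G$ has a parent in $S\cup G$. If
$|S|\le N$, then
\begin{equation}\label{eqn:count}
\text{at most $(2e\Delta)^N$ sets of at most $N$ nodes grow from $S$.}
\end{equation}
Indeed, a breadth-first search from $S$ through $G$ inspects at most $2N\Delta$ children. The
set $G$ is determined by the at most $N$ inspections that discover a new node of $G$.

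\begin{lemma}\label{lma:expand}
For all large $\mu$, the permutations can be chosen so that the following holds for every $w$.
If $S$ is a set of nodes $(u,z)$ in which every $u$ is a prefix of $w$, and $G$ grows from $S$
with $|G|\le RT$, then
\[
|G|\le2|\sigma(G)|+2r|S|+T.
\]
\end{lemma}
\begin{proof}
Choose the permutations independently and uniformly. A violation with $|G|=N$ and $|S|=s$ has
$N>T$, $s<N/(2r)$, and $|\sigma(G)|<N/2$. For such $N$ and $s$, the number of pairs $(w,S)$ is
at most $2^{2T}((2R+1)Q^r)^s\le4^NQ^{2rs}\le(4Q)^N$. By~(\ref{eqn:count}), each pair allows at
most $(2e\Delta)^N$ sets $G$.

Fix $G$ and expose the machines of its nodes one at a time. Each label is uniform over at least
$Q^r-N\ge Q^r/2$ values. So it repeats an earlier machine with conditional probability at most
$2N/Q^r\le2Q^{-10}$. The probability of $N/2$ or more repetitions is at most
$2^N(2Q^{-10})^{N/2}\le(3Q^{-5})^N$. Altogether, a violation has probability at most
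$\sum_{N\ge1}(N+1)(66r/Q^2)^N$, which is less than 1 for large $\mu$.
\end{proof}

\paragraph{The jobs.}
Fix a family $\mathcal X$ of subsets of $\Sigma$ with the following property: for any disjoint
$Z,Z'\subseteq\Sigma$ with $|Z|+|Z'|\le T$, some $\chi\in\mathcal X$ contains $Z$ and is disjoint
from $Z'$. There are at most $(2Q^r+1)^T$ such pairs, and a random subset works for a given pair
with probability at least $2^{-T}$. By a union bound, we may take $|\mathcal X|=2^{O(T)}$.

Write step $t$ as $t=(j-1)\mu+s$, where $1\le j\le R$ and $0\le s<\mu$. Let $[z]_s$ be the label
$z$ with its last $\mu-s$ bits set to zero. Note that $[z\oplus w_j]_s$ can be computed from $z$
and the first $t$ bits of $w$. A node $(u,z)$ is {\em alive} if $u$ begins with these $t$ bits.
For $Y\subseteq\Sigma$, let $\hat Y=\{(w_{\le j-1},y):y\in Y\}$.

The batch $B_t$ has one job for each triple $(Y,\chi,F)$ such that $|Y|\le R$,
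$\chi\in\mathcal X$, and $F$ is a set of fewer than $R$ nodes that grows from $\hat Y$. This job
consists of the following machines:
\begin{itemize}
\item every $(j,1,z)$ with $[z]_s\notin Y\cup\chi$;
\item every $(j,2,z)$ with $[z\oplus w_j]_s\in\chi\setminus Y$;
\item $\sigma(\nu)$ for every alive node $\nu\notin F$ that has a parent in $\hat Y\cup F$.
\end{itemize}

\subsection{Analysis of the Game}

Each batch has at most $(Q^r+1)^R\,|\mathcal X|\,(2e\Delta)^R=2^{O(T)}$ jobs, which proves~(a).

For~(b), consider a job $(Y,\chi,F)$ and let $y=[\xi_j]_s$. If $y\notin Y$, the job contains
either $(j,1,\xi_j)$ or $(j,2,\xi_j\oplus w_j)$. If $y\in Y$, the alive nodes $(w_{\le i},\xi_i)$
for $j\le i<j+R$ form a path that starts at a child of $(w_{\le j-1},y)\in\hat Y$. They cannot
all lie in $F$. The machine of the first one outside $F$ belongs both to the job and to
$H(w,\xi)$.

For~(c), fix a deterministic algorithm. Let $A_t$ be its set of active machines after step $t$,
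and let $A=A_{T-1}$. At step $t=(j-1)\mu+s$, define
\[
Z_t=\{[z]_s:(j,1,z)\in A_t\},\qquad
Z_t'=\{[z\oplus w_j]_s:(j,2,z)\in A_t\},\qquad
Y_t=Z_t\cap Z_t'.
\]
Let $F_t$ be the largest set of alive nodes with machines in $A_t$ that grows from $\hat Y_t$.
Every step falls in at least one of three categories:
\begin{enumerate}
\item $A_t$ has more than $T$ machines in row $j$.
\item $|Y_t|>R$.
\item $|F_t|\ge R$.
\end{enumerate}
Otherwise, choose $\chi\in\mathcal X$ that contains $Z_t\setminus Y_t$ and is disjoint from
$Z_t'\setminus Y_t$. The job $(Y_t,\chi,F_t)$ contains no active machine of kind 1 or 2. By the
maximality of $F_t$, it contains no active machine of kind 3 either, so it is not covered.

At most $|A|/T$ rows ever have more than $T$ active machines, so the first category has at most
$\mu|A|/T=|A|/R$ steps. The next lemma shows that the second has at most $4\ex|A|/R$ steps in
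expectation.

\begin{lemma}\label{lma:match}
$\sum_t\ex|Y_t|\le4\,\ex|A|$.
\end{lemma}
\begin{proof}
Fix a row $j$, and write $Y^s$ for $Y_{(j-1)\mu+s}$. Let $N$ be the number of machines of kinds 1
and 2 in row $j$ of $A$. Let $a_s$ count those activated at step $(j-1)\mu+s$, where $a_0$ also
includes all those activated earlier. Store the labels of the active machines of these two kinds
in two binary tries. Let $f_s$ be the number of vertices with two children at depth
$(r-1)\mu+s$ in the two final tries. Then $\sum_s a_s\le N$, $\sum_s f_s\le N$, and
$|Y^0|\le a_0$.

Each $y\in Y^s$ corresponds to one vertex at that depth in each current trie, and distinct $y$
give distinct vertices. Suppose that these two vertices have $k,k'\in\{1,2\}$ children. The next
bit of $w$ matches each pair of children with probability $1/2$. So, before any new activation,
the expected number of members of $Y^{s+1}$ that extend $y$ is
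$kk'/2\le1/2+(k-1)+(k'-1)$. Every member of $Y^{s+1}$ at this point extends a member of $Y^s$,
and each new activation adds at most one more. Hence, for $s<\mu-1$,
\[
\ex|Y^{s+1}|\le\tfrac12\ex|Y^s|+\ex f_s+\ex a_{s+1}.
\]
Summing over $s$ gives $\sum_s\ex|Y^s|\le4\,\ex N$. The lemma follows by summing over the rows.
\end{proof}

\begin{lemma}\label{lma:third}
The expected number of steps in the third category is at most $((16r+4)\ex|A|+2T)/R$.
\end{lemma}
\begin{proof}
For such a step, let $G_t$ consist of the first $R$ nodes of $F_t$ in order of rows. This set
grows from $\hat Y_t$. Its nodes lie in row $j$ or later, so each of them specifies a value for
bit $t+1$ of $w$. Let $G_t'$ be the set of those that specify the wrong value. Given the first $t$
bits, the expected size of $G_t'$ is $R/2$. Also, $G_t'$ grows from $\hat Y_t$, because a node and
its parent in $G_t$ specify the same value.

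The sets $G_t'$ are disjoint, since the nodes of $G_t'$ first disagree with $w$ at bit $t+1$.
Their union $G$ has at most $RT$ nodes, grows from $\bigcup_t\hat Y_t$, and satisfies
$\sigma(G)\subseteq A$. Lemmas~\ref{lma:expand} and~\ref{lma:match} give
$\ex|G|\le(8r+2)\ex|A|+T$. Dividing by $R/2$ proves the lemma.
\end{proof}

Adding the three bounds gives $T\le((16r+9)\ex|A|+2T)/R$. For $R\ge4$, this implies
$\ex|A|\ge RT/(50r)$, which completes the proof of Lemma~\ref{lma:game}.

\subsection{Reusing the Labels}

The walk in Lemma~\ref{lma:game}(b) is arbitrary, so it can itself contain the solution of another
game. To arrange this, we need the following classical fact~\cite{Ben}.

\begin{lemma}\label{lma:benes}
For a finite set $X$, every permutation $\pi$ of $X^r$ is a composition of $2r-1$ permutations,
each of which alters only one coordinate.
\end{lemma}
\begin{proof}
The case $r=1$ is trivial. For $r>1$, form a bipartite multigraph on two copies of $X^{r-1}$. For
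each $z$, it has an edge from the last $r-1$ coordinates of $z$ to those of $\pi(z)$. This graph
is $|X|$-regular, so by K\H{o}nig's theorem it has a proper edge coloring with color set $X$. First
replace the first coordinate of each $z$ by the color of its edge. Then, within each color,
permute the other coordinates along the edges; by induction this takes $2r-3$ steps. Finally,
correct the first coordinate.
\end{proof}

\paragraph{Refining a walk.}
Given a secret $w$ and a row $j$, Lemma~\ref{lma:benes} provides permutations
$\psi_{j,1},\ldots,\psi_{j,4r}$ of $\Sigma$ with
\[
\psi_{j,1}(z)=z,\qquad \psi_{j,2}(z)=z\oplus w_j,\qquad
\psi_{j,2r+1}(z)=\pi_{w_{\le j}}(z),\qquad \psi_{j,4r}(z)=z,
\]
such that $\psi_{j,1}(z),\ldots,\psi_{j,4r}(z)$ is a walk for every $z$. Take a walk whose length
is a multiple of $2R$, and cut it into {\em segments} of length $2R$. Its {\em refinement by $w$}
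replaces the $j$-th entry $z$ of each segment by $\psi_{j,1}(z),\ldots,\psi_{j,4r}(z)$. The result
is again a walk, and it is $4r$ times longer.

\paragraph{Playing $\mu$ games on the same machines.}
Draw independent secrets $w^1,\ldots,w^\mu$. Let $\xi^\mu$ be a fixed walk of length $2R$, and let
$\xi^{d-1}$ be the refinement of $\xi^d$ by $w^d$, for $d=\mu,\ldots,1$. The final walk $\xi^0$ has
length $P=2R(4r)^\mu$. The machines are the pairs $(x,z)\in[P]\times\Sigma$, and the intended
solution consists of the $P$ machines $(x,\xi^0_x)$.

We play {\em levels} $d=1,\ldots,\mu$ in this order. Each position $x'$ of $\xi^{d-1}$ has
$(4r)^{d-1}$ descendant positions $x$ in $\xi^0$. For each of them,
$\xi^0_x=\phi_x(\xi^{d-1}_{x'})$, where the permutation $\phi_x$ depends only on $x$ and
$w^1,\ldots,w^{d-1}$.

Level $d$ has one copy of the basic game, with secret $w^d$, for each segment of $\xi^d$ and each
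offset $o\in[(4r)^{d-1}]$. The machine $(j,a,z)$ of this copy is identified as follows. Among the
$4r$ positions of $\xi^{d-1}$ that replace the $j$-th entry of the segment, let $x'$ be position
number $1$, $2$, or $2r+1$, for $a=1$, $2$, or $3$ respectively. Let $x$ be the $o$-th descendant
of $x'$. Then $(j,a,z)$ is the machine $(x,\phi_x(z))$. All copies release their batch $B_t$ before
any copy releases $B_{t+1}$.

There are $(4r)^{\mu-1}=P/(8rR)$ copies, and they use disjoint sets of machines. In the copy for a
segment $\xi$, the intended solution contains $H(w^d,\xi)$, so it covers every job. The jobs
released up to step $t$ of level $d$ depend only on earlier secrets and on the first $t$ bits of
$w^d$. Thus Lemma~\ref{lma:game}(c) applies to each copy. At the end of every level, the expected
number of active machines is therefore at least
\begin{equation}\label{eqn:level}
\frac{P}{8rR}\cdot\frac{RT}{50r}=\frac{PT}{400r^2}.
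\end{equation}

\paragraph{Amplification.}
It remains to make the algorithm pay~(\ref{eqn:level}) anew in each level. We do this as
in~\cite{Kor,Lev}. Take $I$ independent copies of the whole construction, and play their $I\mu$
levels one after another as {\em rounds}. A machine is now a tuple $(x,z_1,\ldots,z_I,\kappa)$ with
$x\in[P]$, $z_1,\ldots,z_I\in\Sigma$, and $\kappa\in\{0,1\}^{I\mu}$. Draw a uniformly random
$\kappa^*\in\{0,1\}^{I\mu}$. A machine is {\em useful} in round $g$ if $\kappa$ agrees with
$\kappa^*$ in the first $g-1$ bits. If round $g$ belongs to the $i$-th construction, replace each
machine $(x,z)$ in its jobs by all useful machines with position $x$ and $z_i=z$.

All jobs are covered by $P$ machines: at each position, combine the $I$ intended labels with
$\kappa^*$. We give the algorithm $\bC=P$. In round $g$, its useful active machines induce an
algorithm for the corresponding level. So at the end of the round, their expected number is at
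least~(\ref{eqn:level}). Bit $g$ of $\kappa^*$ is independent of everything seen so far, so half of
them, in expectation, first disagree with $\kappa^*$ at bit $g$. No machine is counted in two
rounds. Hence
\[
\alpha\ge\frac{I\mu T}{800r^2}.
\]

\paragraph{Choice of parameters.}
The instance has at most $I\,2^{cT}$ jobs, for a constant $c\ge1$. It has
$P(Q^r2^\mu)^I\le m_0^I$ machines, where
\[
m_0=PQ^{r+1}=2Q^{3h+12+\log(4r)}\le R^{3+\gamma}.
\]
Let $\lambda=\log(n/\log m)$, and first suppose that $\lambda$ exceeds a large constant. Choose the
largest $\mu$ with $cT\le\lambda$. Then $T=\Omega(\lambda)$ and $m_0\le\log^{3+\gamma}n\le m$. Let
$I=\lfloor\log m/\log m_0\rfloor\ge1$. The instance has at most $m$ machines and at most
$2^\lambda\log m=n$ jobs. Since $\log m_0=O(\mu)$, we have $I\mu=\Omega(\log m)$, and so
$\alpha=\Omega(\lambda\log m)=\Omega(\rho(m,n))$.

Otherwise, $\rho(m,n)=O(k)$ for $k=\min\{n,\lfloor\log m\rfloor\}$. In this case the machines are
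just the strings $\kappa\in\{0,1\}^k$, and round $g$ has a single job consisting of all useful
machines. The machine $\kappa^*$ covers every job, and the same counting gives $\alpha\ge k/2$.
This proves Theorem~\ref{thm:lower}.

\section{The Algorithm for Few Machines}\label{sec:few}

Finally, we prove Theorem~\ref{thm:few}. As in Section~\ref{sec:fractional}, we may assume that $q$
is finite. Following Korman~\cite{Kor}, we sample a candidate for the optimal set of machines. We
update the distribution in the style of the weighted majority algorithm~\cite{LW}.

\subsection{The Algorithm}

Let $k=\lceil\sqrt{m/\ln m}\,\rceil$, and call machine $i$ {\em cheap} if $c_i\le\bC/k$. A
{\em candidate} consists of all cheap machines together with other machines of total cost at most
$\bC$. There are at most $e^B$ candidates, where $B=k\ln(m+1)$, and some candidate $H^*$ contains
$M_\opt$. Every candidate starts with weight 1. Let $\lambda=(42q\bL)^q/B$.

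The algorithm runs in phases. In a phase, every candidate simulates the greedy algorithm on its own
machines, starting from the true loads. It places each job $j$ so as to minimize the increase $d$
in the sum of the $q$-th powers of the loads. For this it is {\em charged} $\max\{d-s\lambda,0\}$,
where $s$ is the number of earlier phases that ended at job $j$. We call $s\lambda$ the
{\em discount}. A candidate {\em expires} at the first job that takes its total charge in the phase
above $\lambda$, and it does not place that job.

At the start of the phase, the algorithm samples a candidate with probability proportional to its
weight. It copies the placements of this candidate until the candidate expires, say at job $j$. It
then halves the weight of every candidate that expired at or before $j$, and starts a new phase with
job $j$.

\subsection{Analysis}

Let $N$ be the number of phases, and let $X$ be the number of times the weight of $H^*$ is halved.
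The cost is at most $(m/k+N)\bC$. The discounts of all jobs, taken in the phases where they are
actually assigned, sum to at most $N\lambda$. Hence $\|\ell\|_q^q\le2N\lambda$. The next two lemmas
give $\ex N\le28B$, so the expected cost is $O(\sqrt{m\log m})\bC$ and
$\ex\|\ell\|_q^q\le56(42q\bL)^q$. This proves Theorem~\ref{thm:few}.

\begin{lemma}\label{lma:expire}
$X\le N/10+B$. Moreover, $X$ is bounded by a constant that depends only on the instance.
\end{lemma}
\begin{proof}
Let $u_i$ be the largest load that the simulation of $H^*$ sees on machine $i$ just before
considering a job, over all phases. In any phase, every placement that contributes to such a load is
for a job that is actually assigned in that phase. These placements raise the sum of $q$-th powers by
at most $\lambda$ plus their discounts. Summing over the phases gives
$\|u\|_q^q\le\|\ell\|_q^q+2N\lambda\le4N\lambda$.

Let $D_j=(u_i+p_{ij})^q-u_i^q$ for $i=\opt(j)$. The charge of $H^*$ for job $j$ at discount
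$s\lambda$ is at most $\max\{D_j-s\lambda,0\}$. Truncate every charge at $\lambda$. The truncated
charges for job $j$ then sum to at most $D_j$ over all $s$. In a phase in which $H^*$ expires, its
truncated charges sum to at least $\lambda$. So, as in~(\ref{eqn:greedy}),
\[
X\lambda\le\sum_jD_j\le(\|u\|_q+\bL)^q-\|u\|_q^q\le\tfrac1{40}\|u\|_q^q+(42q\bL)^q.
\]
For the last inequality, use $e^{1/41}<1+1/40$ if $\|u\|_q\ge41q\bL$, and
$\|u\|_q+\bL\le42q\bL$ otherwise. This proves the first claim. The second follows because no job is
ever placed with infinite processing time, so the $D_j$ are bounded.
\end{proof}

\begin{lemma}
$\ex N\le2+7B+5\,\ex X$. In particular, $\ex N$ is finite.
\end{lemma}
\begin{proof}
The input is fixed. So, at the start of a phase, the history determines the job at which each
candidate would expire, if any. Call the phase {\em good} if candidates holding at least half of the
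weight would expire no later than the sampled one. This has conditional probability at least $1/2$,
so $\ex N$ is at most twice the expected number of good phases.

Each good phase other than the last phase multiplies the total weight by at most $3/4$. The total
weight starts at no more than $e^B$ and never falls below $2^{-X}$. Hence there are at most
$1+(B+X\ln2)/\ln(4/3)\le1+3.5B+2.5X$ good phases. Finiteness follows from Lemma~\ref{lma:expire}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAABN}
N.~Alon, B.~Awerbuch, Y.~Azar, N.~Buchbinder, and J.~Naor.
The online set cover problem. {\em SIAM J. Comput.}, 39(2), 2009.

\bibitem{AAFPW}
J.~Aspnes, Y.~Azar, A.~Fiat, S.~Plotkin, and O.~Waarts.
On-line routing of virtual circuits with applications to load balancing and machine scheduling.
{\em J. ACM}, 44(3), 1997.

\bibitem{AAGKKV}
B.~Awerbuch, Y.~Azar, E.~F. Grove, M.-Y. Kao, P.~Krishnan, and J.~S. Vitter.
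Load balancing in the $L_p$ norm. In {\em FOCS}, 1995.

\bibitem{ABFP}
Y.~Azar, U.~Bhaskar, L.~Fleischer, and D.~Panigrahi.
Online mixed packing and covering. In {\em SODA}, 2013.

\bibitem{ACP}
Y.~Azar, I.~R. Cohen, and D.~Panigrahi.
Online covering with convex objectives and applications. arXiv:1412.3507, 2014.

\bibitem{ANR}
Y.~Azar, J.~Naor, and R.~Rom.
The competitiveness of on-line assignments. {\em J. Algorithms}, 18(2), 1995.

\bibitem{AP}
Y.~Azar and D.~Panigrahi.
Online load balancing on unrelated machines with startup costs. arXiv:1203.4619, 2012.

\bibitem{Ben}
V.~E. Bene\v{s}.
{\em Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.

\bibitem{BF}
U.~Bhaskar and L.~Fleischer.
Online mixed packing and covering. arXiv:1203.6695, 2012.

\bibitem{Car}
I.~Caragiannis.
Better bounds for online load balancing on unrelated machines. In {\em SODA}, 2008.

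\bibitem{DN}
I.~Doron-Arad and J.~Naor.
A tight $\widetilde\Omega(\sqrt m)$ information-theoretic lower bound for randomized online set
cover. arXiv:2609.12183, 2026.

\bibitem{KMPS}
T.~Kesselheim, M.~Molinaro, K.~Patton, and S.~Singla.
Integral online algorithms for set cover and load balancing with convex objectives.
arXiv:2508.18383, 2025.

\bibitem{KLS}
S.~Khuller, J.~Li, and B.~Saha.
Energy efficient scheduling via partial shutdown. In {\em SODA}, 2010.

\bibitem{Kor}
S.~Korman.
On the use of randomization in the online set cover problem.
Master's thesis, Weizmann Institute of Science, 2004.

\bibitem{Lev}
R.~Levin.
An $\tilde\Omega(\log n\log m)$ information-theoretic lower bound for randomized online set cover.
arXiv:2609.20610, 2026.

\bibitem{LW}
N.~Littlestone and M.~K. Warmuth.
The weighted majority algorithm. {\em Inform. and Comput.}, 108(2), 1994.

\bibitem{LY}
C.~Lund and M.~Yannakakis.
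On the hardness of approximating minimization problems. {\em J. ACM}, 41(5), 1994.

\end{thebibliography}

\end{document}
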